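\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\II}{\mathcal I}
\newcommand{\HH}{\mathrm H}
\newcommand{\RR}{\mathrm R}
\newcommand{\JJ}{\mathrm J}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
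\DeclareMathOperator{\inv}{inv}

\title[Brauer-Manin obstructions for general hypersurfaces]{Brauer-Manin obstructions for general hypersurfaces of large degree over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Brauer group of a smooth projective hypersurface of dimension at least $3$ is constant, so it gives no obstruction to the Hasse principle. Over a global function field, we show that this changes completely after a Weil restriction along a power of Frobenius, which alters neither the rational nor the adelic points. If $X$ is a general hypersurface of degree at least $(n+1)^{15}$ in a smooth projective variety of dimension $n$, then the Brauer-Manin set of this Weil restriction is exactly the set of rational points of $X$. The result holds in every positive characteristic, for every finite field of constants, and for a set of equations of density one. The main step is to prove that a jet space of $X$ is affine.
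\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and notation}

Let $k$ be a global function field of characteristic $p$, with ring of adeles $\A$, and let $X$ be a projective variety over $k$. Its rational points lie in the compact space $X(\A)=\prod_vX(k_v)$. A basic problem is to find reciprocity laws which single them out, or which at least detect whether there are any. The classical candidate is the Brauer-Manin set $X(\A)^{\Br}$.

The Brauer-Manin obstruction is known to be the only one for many varieties which are tied to algebraic groups. \DJ onlagi\'c \cite{Don24} proved this for homogeneous spaces of all commutative affine group schemes of finite type, by means of Rosengarten's Tate duality. Homogeneous spaces of reductive and pseudo-reductive groups are treated in \cite{DH21} and \cite{Don25}. Among varieties of general type, Poonen and Voloch \cite{PV10} handled a large class of subvarieties of abelian varieties, and Creutz and Voloch \cite{CV} all nonisotrivial curves of genus at least $2$. Obstructions coming from differential forms on $X$ are studied in \cite{BeV26} and \cite{LS26}.

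None of this applies to a variety given by one equation in five or more homogeneous variables. A smooth hypersurface $X\subset\PP^n_k$ with $n\geq4$ is geometrically simply connected and satisfies $\Br(X)=\Br(k)$ (see the appendices of \cite{PV04}, and \cite{CS24}, \S7.2, for the $p$-primary part). Hence $X(\A)^{\Br}=X(\A)$. On the other hand, in large degree the Hasse principle is expected to fail very often (\cite{SW95}, \cite{PV04}). This raises the question of whether any reciprocity law accounts for these failures.

We show that the reciprocity law for the Brauer group does account for them, provided it is applied to a different model of the same Diophantine problem. For a power $q$ of $p$, let $\RR_qX$ be the Weil restriction of $X$ from $k$ to the subfield $k^q$ of $q$-th powers. It has the same rational and adelic points as $X$, so its Brauer group cuts out a closed set
$$X(k)\subseteq X(\A)^{\Br,q}\subseteq X(\A).$$
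The following is the case of projective space in Theorem \ref{thmmain} and Proposition \ref{propdens}.

\begin{mainthm}
Let $n\geq2$ and $d\geq(n+1)^{15}$, and let $q\geq(n+1)^4$ be a power of $p$. For all hypersurfaces $X\subset\PP^n_k$ of degree $d$, apart from a set of density zero,
$$X(k)=X(\A)^{\Br,q}.$$
If such an $X$ has no rational point, then finitely many cyclic algebras of degree $p$ on $\RR_qX$ already obstruct the Hasse principle.
\end{mainthm}

The excluded equations lie in the zero set of a nonzero polynomial on the space of forms, viewed as a vector space over $k^q$. For the others, the equality persists over all finite separable extensions of $k$, for all closed subschemes and finite covers of $X$, and after omitting any finite set of places. Moreover, $\PP^n$ may be replaced by any smooth projective variety. The inseparability of $k/k^q$ is essential to the method. Indeed, Weil restriction along an extension of number fields does not change the Brauer-Manin set \cite{Zha26}.

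Section 2 reduces the theorem to the assertion that $\RR_qX$ is affine. This step is a variant of a theorem of Harari and Voloch \cite{HV13}. It rests on the residue pairing, which is the form taken by Tate duality for the additive group (compare \cite{Don24}, \S6). The new point is the affineness. Over an algebraic closure, $\RR_qX$ becomes a space of jets of sections of $X$. The idea of exploiting affine jet spaces in characteristic $p$ goes back to Buium and Voloch \cite{BV96} for curves. Gillet and R\"ossler \cite{GR18} used jet spaces for varieties with ample cotangent bundle, a property which smooth hypersurfaces in $\PP^n$ never have for $n\geq3$. In characteristic $0$, Mourougane \cite{Mou12} used jets to study sections of families of hypersurfaces.

In Section 3 we place a jet space of $X$ inside a Hilbert scheme of points, as the complement of the zero scheme of a Wronskian section of a line bundle $W$. It then suffices to show that $W$ is ample for one equation. We do this in Section 4, for an equation of Fermat type. The plan of combining Wronskians, openness of ampleness and equations of Fermat type is that of Brotbek's proof of the Kobayashi conjecture \cite{Bro17}. Compactifications of jet spaces by Hilbert schemes were used by B\'erczi \cite{Ber19}, and sums of high powers of monomials by Masuda and Noguchi \cite{MN96}. We apply these ideas to a nonreduced thickening of $X$, which records how its equation varies. We also replace Brotbek's maps to Grassmannians by a direct degree estimate on curves. This estimate is independent of the characteristic and gives a bound polynomial in $n$. (For the Kobayashi conjecture, polynomial bounds are due to B\'erczi and Kirwan \cite{BK24}.)

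The main theorem is deduced in Section 5. In Section 6 we construct hypersurfaces which violate the Hasse principle and to which the obstruction applies. We also show that constant hypersurfaces have to be excluded. We make no attempt to optimize the bound on $d$, and we prove nothing about smaller degrees.

We use the following notation:
\begin{itemize}
\item $q$ is a power of $p$, unrelated to the size of the constant field, and $k_0\coloneqq k^q$;
\item $\A_0$ is the ring of adeles of $k_0$;
\item for a finite set $S$ of places, $\A^S$ and $\A_0^S$ are the adeles without their components in $S$;
\item $\Br(Y)=\HH^2(Y,\mathbf G_{\mathrm m})$, and $L^e=L^{\otimes e}$ for a line bundle $L$;
\item for $I=(i_0,\ldots,i_n)$ and $u=(u_0,\ldots,u_n)$, we put $u^I=u_0^{i_0}\cdots u_n^{i_n}$.
\end{itemize}

\section{The Brauer-Manin obstruction and Weil restriction along Frobenius}

The field $k_0$ is a global function field. If $t\in k\setminus k^p$, then $1,t,\ldots,t^{q-1}$ is a basis of $k$ over $k_0$. Each place $v$ of $k_0$ extends uniquely to $k$, and we have $k\otimes_{k_0}k_{0,v}=k_v$ and $k\otimes_{k_0}\A^S_0=\A^S$.

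Let $X$ be a projective $k$-scheme. Its Weil restriction $\RR_qX$ is the quasi-projective $k_0$-scheme whose points in a $k_0$-algebra $T$ are $X(k\otimes_{k_0}T)$ (see \cite{CGP15}, A.5). Thus
$$(\RR_qX)(k_0)=X(k),\qquad(\RR_qX)(k_{0,v})=X(k_v),\qquad(\RR_qX)(\A_0^S)=X(\A^S).$$
The last two identifications are homeomorphisms (\cite{Con12}, Examples 2.4 and 4.2). In particular these spaces are compact, although $\RR_qX$ is in general not proper.

\begin{defn}
Let $S$ be a finite set of places. We write $\Br_S(\RR_qX)$ for the group of classes in $\Br(\RR_qX)$ which vanish at every point of $X(k_v)$ for every $v\in S$. We set
$$X(\A^S)^{\Br,q}\coloneqq\Big\{(P_v)\in X(\A^S)\;:\;\sum\nolimits_{v\notin S}\inv_v\alpha(P_v)=0\ \text{ for all }\alpha\in\Br_S(\RR_qX)\Big\},$$
where $\inv_v:\Br(k_{0,v})\to\mathbf Q/\mathbf Z$ is the local invariant. For $S=\varnothing$, this is the Brauer-Manin set $X(\A)^{\Br,q}$ of $\RR_qX$.
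\end{defn}

Each sum is finite and is a locally constant function of $(P_v)$ (\cite{Poo17}, \S8.2). Therefore $X(\A^S)^{\Br,q}$ is closed. It contains $X(k)$ by the reciprocity law for $\Br(k_0)$.

\begin{lem}\label{lemstab}
Let $X$ be a projective $k$-scheme such that $\RR_qX$ is affine. Let $K/k$ be a finite separable extension and $Y\to X_K$ a finite morphism. Then the $K^q$-scheme $\RR_qY$ is affine.
\end{lem}
\begin{proof}
Separability gives $K=k\otimes_{k_0}K^q$, so $\RR_q(X_K)=(\RR_qX)_{K^q}$ is affine. We may thus assume $K=k$. For any field $T$ over $k_0$, the scheme $\Spec(k\otimes_{k_0}T)$ has a single point. Hence, as $V$ runs over the affine open subschemes of $X$, the affine open subschemes $\RR_qV$ cover $\RR_qX$. The preimage of $\RR_qV$ in $\RR_qY$ is $\RR_q(Y\times_XV)$, which is affine. So $\RR_qY\to\RR_qX$ is an affine morphism.
\end{proof}

For $S=\varnothing$, part (a) of the next statement is the theorem of Harari and Voloch \cite{HV13}, applied to $\RR_qX$. The rest uses the compactness of the local points.

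\begin{prop}\label{proparith}
Let $X$ be a projective $k$-scheme such that $\RR_qX$ is affine, and let $S$ be a finite set of places. Then:
\begin{enumerate}[a)]
\item $X(k)=X(\A^S)^{\Br,q}$.
\item The set $X(k)$ is finite.
\item If $X(k)=\varnothing$, there are finitely many cyclic algebras of degree $p$, with classes in $\Br_S(\RR_qX)$, such that no point of $X(\A^S)$ is orthogonal to all of them.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $s\in k_0\setminus k_0^p$. For a regular function $f$ on a $k_0$-scheme, let $[f,s)$ be the cyclic Azumaya algebra with generators $y,z$ and relations $y^p-y=f$, $z^p=s$, $zy=(y+1)z$. For $a\in k_{0,v}$, put
$$\psi_v(a)\coloneqq\inv_v[a,s)=\tfrac1p\,\mathrm{Tr}_{\mathbf F_v/\mathbf F_p}\,\mathrm{res}_v(a\,\mathrm ds/s),$$
where $\mathbf F_v$ is the residue field (\cite{Ser79}, XIV, \S5). Then $\psi=\sum_v\psi_v$ is a nontrivial continuous character of $\A_0/k_0$. The pairing $(a,b)\mapsto\psi(ab)$ identifies $\A_0$ with its Pontryagin dual, and the annihilator of $k_0$ is $k_0$ (\cite{Wei74}, IV, \S2).

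Let $f$ be a regular function on $\RR_qX$. For $v\in S$, the set $f(X(k_v))\subseteq k_{0,v}$ is compact. So there is a compact open subgroup $G_v\subset k_{0,v}$ such that $\psi_v(cf(P))=0$ for all $c\in G_v$ and $P\in X(k_v)$. Put $G=\prod_{v\in S}G_v\times\A_0^S$. Its annihilator $G^\perp$ is a compact subgroup of $\prod_{v\in S}k_{0,v}$. For every $c\in k_0\cap G$, the class of $[cf,s)$ lies in $\Br_S(\RR_qX)$.

Suppose that $(P_v)\in X(\A^S)$ is orthogonal to all these classes. Let $a\in\A_0$ have components $f(P_v)$ for $v\notin S$ and $0$ for $v\in S$. Then $a$ belongs to $(k_0\cap G)^\perp$, which is the closure of $k_0+G^\perp$. The latter group is already closed, being the sum of a closed group and a compact one. Hence there is $b\in k_0$ with $f(P_v)=b$ for all $v\notin S$.

Now choose a closed immersion $(f_1,\ldots,f_r)$ of $\RR_qX$ into an affine space over $k_0$, and apply this to each $f_i$. We find that all the $P_v$ are equal to one point of $k_0^r$. This point lies on $\RR_qX$, which proves (a). Only the algebras $[cf_i,s)$ were used, so (c) follows from the compactness of $X(\A^S)$. Finally, $X(k)$ is the intersection in $\A_0^r$ of the compact set $X(\A)$ with the closed discrete set $k_0^r$. This proves (b).
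\end{proof}

\begin{rem}
Any projective variety is the image of an affine one by a map which is surjective on rational and adelic points, for instance a torsor under a vector bundle. The theorem of \cite{HV13} applies to that affine variety, but its adelic space is not compact, and nothing like (b) or (c) follows. What matters in Proposition \ref{proparith} is that one scheme is affine and has a compact adelic space at the same time.
\end{rem}

\section{Jet spaces and Hilbert schemes}

In this section and the next, $\kappa$ is an algebraically closed field of any characteristic. Fix $\ell\geq1$ and let $\Lambda=\kappa[\varepsilon]/(\varepsilon^\ell)$. For a projective $\Lambda$-scheme $\XX$, its \emph{jet space} $\JJ(\XX)$ is the Weil restriction of $\XX$ from $\Lambda$ to $\kappa$.

Let $\MM$ be a smooth projective $\Lambda$-scheme of pure relative dimension $n$, with special fibre $\MM_0$. Let $L$ be a line bundle on $\MM$ which is very ample over $\Lambda$. The scheme $\JJ(\MM)$ is smooth of dimension $n\ell$, and reduction modulo $\varepsilon$ maps it to $\MM_0$.

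We now forget the $\Lambda$-structure and regard $\MM$ as a nonreduced projective scheme over $\kappa$, on which $\varepsilon$ is a function. The bundle $L$ is very ample over $\kappa$, as one sees from the embedding $\PP^r_\Lambda\subset\PP^r_\kappa\times\PP^1_\kappa$ and the Segre map. Let $H=\Hilb^\ell(\MM/\kappa)$ be the Hilbert scheme of subschemes of length $\ell$, with universal family $\pi:Z\to H$. For $e\geq0$, define the vector bundle of rank $\ell$
$$E_e\coloneqq\pi_*(L^e|_Z).$$
The ideal sheaf of a subscheme of length $\ell$ in a projective space is $\ell$-regular \cite{Got78}. Hence, for $e\geq\ell$:
\begin{equation}\label{eqreg}
E_e\text{ is generated by }\HH^0(\MM,L^e),\text{ and }\det E_e\text{ is very ample on }H.
\end{equation}

\begin{defn}
The \emph{Wronskian bundle} on $H$ is $W\coloneqq\det E_0$. The \emph{Wronskian section} is
$$\omega\coloneqq1\wedge\varepsilon\wedge\cdots\wedge\varepsilon^{\ell-1}\in\HH^0(H,W).$$
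\end{defn}

\begin{lem}\label{lemjets}
For every closed subscheme $\XX\subseteq\MM$, the jet space $\JJ(\XX)$ is the open subscheme of $\Hilb^\ell(\XX/\kappa)$ on which $\omega$ is invertible.
\end{lem}
\begin{proof}
Let $\xi\subseteq\XX\times_\kappa T$ be finite locally free of degree $\ell$ over a $\kappa$-scheme $T$. The section $\omega$ is the determinant of the algebra map $\Lambda\otimes_\kappa\OO_T\to\pi_*\OO_\xi$. So it is invertible exactly when $\xi\to\Spec\Lambda\times_\kappa T$ is an isomorphism. This says that $\xi$ is the graph of a $\Lambda$-morphism $\Spec\Lambda\times_\kappa T\to\XX$.
\end{proof}

Let $\Pi\subseteq\MM_0\times H$ be the closure of the graph of $\JJ(\MM)\to\MM_0$, with its reduced structure. It is projective of dimension $n\ell$. Since $\JJ(\MM)$ is reduced, the open subscheme of $\Pi$ where $\omega$ is invertible is isomorphic to $\JJ(\MM)$.

For every point $(x,\xi)\in\Pi$, the subscheme $\xi$ is supported at the single point $x$. Indeed, this holds over the dense open set $\JJ(\MM)$, and the preimage of that set in the universal family over $\Pi$ is dense by flatness. It follows that the proper map $\Pi\to H$ is finite. By \eqref{eqreg}, the bundle $\det E_e$ is therefore ample on $\Pi$ for $e\geq\ell$.

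A section $F\in\HH^0(\MM,L^d)$ has a zero scheme $\XX_F\subseteq\MM$. It also induces a section of $E_d$, whose zero scheme on $\Pi$ we denote by $\Pi_F$. Thus $\Pi_F$ parametrizes the pairs $(x,\xi)\in\Pi$ with $\xi\subseteq\XX_F$.

\begin{prop}\label{propopen}
The set $U_d$ of sections $F\in\HH^0(\MM,L^d)$ such that $W$ is ample on $\Pi_F$ is Zariski open in this $\kappa$-vector space. For $F\in U_d$, the jet space $\JJ(\XX_F)$ is affine.
\end{prop}
\begin{proof}
The schemes $\Pi_F$ are the fibres of a projective morphism to the affine space of sections. Ampleness on the fibres of a proper morphism is an open condition, without any flatness assumption (\cite{EGA}, Corollaire 9.6.4). By Lemma \ref{lemjets}, $\JJ(\XX_F)$ is the open subscheme of $\Pi_F$ where the section $\omega$ of $W$ is invertible. It is affine when $W$ is ample on the projective scheme $\Pi_F$.
\end{proof}

\section{Ampleness for equations of Fermat type}

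We keep the notation of Section 3 and assume
$$n\geq2,\qquad\ell=(n+1)^4,\qquad d\geq(n+1)^{15}.$$
Our aim is to show that $U_d$ is not empty. Write $d=e+nN$ with $\ell\leq e<\ell+n$, and put
$$N'\coloneqq N-n^2(n+1)^{12}.$$
Since $e<2\ell$ and $(n+1)^3-n^3>3n^2$, we have $nN'>3n^2(n+1)^{12}-2\ell>2n^2\ell^2>n^2e\ell$. Thus
\begin{equation}\label{eqnum}
N>N'>ne\ell.
\end{equation}

Choose $\sigma_0,\ldots,\sigma_n\in\HH^0(\MM,L)$ without a common zero. Let $\II$ be the set of tuples $I\in\mathbf Z_{\geq0}^{n+1}$ with sum $n$ and with at most two nonzero entries. Its cardinality $m$ is at most $(n+1)^3$, so
\begin{equation}\label{eqm}
(n+1)m\leq\ell.
\end{equation}
We consider equations of the form
\begin{equation}\label{eqfermat}
F=\sum_{I\in\II}a_I\,\sigma^{NI},\qquad a_I\in\HH^0(\MM,L^e).
\end{equation}
If $\xi\subseteq\XX_F$, then the terms of this sum satisfy a linear relation on $\xi$. The first step is to ensure that they satisfy few others.

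\begin{lem}\label{lemgeneric}
The sections $a_I$ can be chosen with the following property. For every $(x,\xi)\in\Pi(\kappa)$, the space of linear relations among the vectors
$$a_I\sigma^{NI}|_\xi\in\HH^0(\xi,L^d),\qquad\text{where }I\in\II\text{ and }\sigma^I(x)\neq0,$$
has dimension at most $n$.
\end{lem}
\begin{proof}
Let $\mathcal A=\HH^0(\MM,L^e)^{\II}$ be the space of all choices. Partition $\Pi$ into finitely many locally closed subsets, according to which of the $\sigma_j(x)$ vanish. It suffices to show that, for each such subset $\Pi'$, the property holds on $\Pi'$ for a general element of $\mathcal A$.

Let $m'\leq m$ be the number of $I$ with $\sigma^I(x)\neq0$ on $\Pi'$. We may assume $m'>n$. Fix $(x,\xi)\in\Pi'(\kappa)$. For each of these $I$, the section $\sigma^{NI}$ is invertible on $\xi$. So by \eqref{eqreg}, the linear map $\mathcal A\to\HH^0(\xi,L^d)^{m'}$ given by the $m'$ vectors is surjective. Among $\ell\times m'$ matrices, those with kernel of dimension at least $n+1$ form a closed subset of codimension
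$$(n+1)(\ell-m'+n+1)>(n+1)\ell-(n+1)m\geq n\ell,$$
by \eqref{eqm}. Since $\dim\Pi'\leq n\ell$, the bad pairs in $\Pi'\times\mathcal A$ form a closed subset of dimension less than $\dim\mathcal A$. Its image in $\mathcal A$ is not dense.
\end{proof}

From now on $F$ is given by \eqref{eqfermat}, with coefficients as in Lemma \ref{lemgeneric}. The next lemma is the main estimate. Its idea is that, modulo the $\ell$-th power of the maximal ideal, the $N$-th power of a unit is a scalar times a polynomial of degree less than $\ell$ in the normalized unit. The scalars have degree proportional to $N$, yet they solve a linear system whose size does not depend on $N$.

\begin{lem}\label{lemestimate}
Let $C$ be a smooth connected projective curve over $\kappa$, with a morphism $(x,\xi):C\to\Pi_F$. Let $E$ be the pullback of $E_e$ to $C$, and let $h=\deg x^*L$. Then:
\begin{enumerate}[a)]
\item $\deg E=\deg_CW+e\ell h$.
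\item $N'h\leq n\deg E$.
\end{enumerate}
\end{lem}
\begin{proof}
The scheme $\xi\subseteq\MM\times C$ is finite flat of degree $\ell$ over $C$, and $x$ is a section of $\xi\to C$ with nilpotent ideal. For a local function $s$ on $\xi$, write $s(x)$ for its restriction to this section, regarded again as a function on $\xi$. The characteristic polynomial of $s$ over $C$ is $(T-s(x))^\ell$. In particular
\begin{equation}\label{eqch}
(s-s(x))^\ell=0,
\end{equation}
and the norm of $s$ is $s(x)^\ell$. Applying this to transition functions, we see that the norm of $L|_\xi$ is $x^*L^\ell$. Hence $\det E\cong W\otimes x^*L^{e\ell}$, which is (a). We prove (b) in three steps.

\smallskip
\emph{Step 1: a linear relation with bounded poles.} Let $J$ be the set of indices $j$ such that $\sigma_j(x)$ is not identically zero on $C$. It is not empty, and by symmetry we may assume $0\in J$. For $j\in J$, let $D_j$ be the divisor of $\sigma_j(x)$, which has degree $h$. Put $D=\sum_{j\in J}D_j$. Let $\II_J\subseteq\II$ consist of the tuples supported in $J$.

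Let $K=\kappa(C)$. On the generic fibre $\xi_K$, the section $\sigma_0$ is invertible. Set
$$f_j=\sigma_j/\sigma_0\in\OO(\xi_K),\qquad u_j=f_j(x)\in K.$$
If $j\notin J$, then $f_j^N=0$ by \eqref{eqch}, because $N\geq\ell$. Dividing the equation $F|_\xi=0$ by $\sigma_0^{nN}$, we therefore obtain the following relation in the $K$-vector space $E_K$:
\begin{equation}\label{eqrel}
\sum_{I\in\II_J}u^{NI}\,b_I=0,\qquad\text{where }\ b_I=a_I\,w_I^N\ \text{ and }\ w_I=f^I/u^I.
\end{equation}

Let us bound the poles of $b_I$. Over a neighbourhood of any point of $C$, trivialize $L|_\xi$, so that $\sigma_j$ becomes a function $s_j$. By \eqref{eqch}, $s_0$ divides $s_0(x)^\ell$. So for $j\in J\setminus\{0\}$, the element
$$\frac{f_j}{u_j}=\frac{s_j}{s_j(x)}\cdot\frac{s_0(x)}{s_0}$$
has poles bounded by $D_j+(\ell-1)D_0\leq\ell D$. Also $f_0/u_0=1$. Hence the poles of $w_I$ are bounded by $n\ell D$. As $w_I(x)=1$, we have
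$$w_I^N=\sum_{i=0}^{\ell-1}\binom Ni(w_I-1)^i.$$
It follows that
\begin{equation}\label{eqpoles}
b_I\in\HH^0(C,E(D')),\qquad\text{where }D'=n\ell^2D\ \text{ and }\ \deg D'\leq n(n+1)\ell^2h.
\end{equation}

The space of $K$-linear relations among the $b_I$, for $I\in\II_J$, has dimension at most $n$. Indeed, these vectors differ from the $a_I\sigma^{NI}|_{\xi_K}$ by nonzero scalars and by the common invertible factor $\sigma_0^{nN}$. The rank of the latter family over $K$ is at least its rank at a closed point of $C$ outside $D$, where Lemma \ref{lemgeneric} applies.

\smallskip
\emph{Step 2: elimination.} Fix $j\in J\setminus\{0\}$. For $0\leq i\leq n$, let $I_i\in\II_J$ be the tuple with entry $n-i$ in position $0$ and entry $i$ in position $j$. Then $u^{NI_i}=u_j^{Ni}$. Let $V\subseteq E_K$ be the span of the $b_I$ for $I\in\II_J\setminus\{I_0,\ldots,I_n\}$. If all the $b_{I_i}$ were in $V$, there would be $n+1$ independent relations. So there is an index $i_0$ with $b_{I_{i_0}}\notin V$.

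Choose a basis of $V$ among the $b_I$; it has at most $m-1$ elements. By \eqref{eqreg}, $E$ is globally generated. So this basis, together with $b_{I_{i_0}}$, can be completed to a basis of $E_K$ by global sections of $E$. Let $\eta$ be the exterior product of the $\ell-1$ members of this basis other than $b_{I_{i_0}}$. By \eqref{eqpoles},
$$c_i\coloneqq\eta\wedge b_{I_i}\in\HH^0\big(C,(\det E)(mD')\big),\qquad c_{i_0}\neq0.$$
Taking the exterior product of \eqref{eqrel} with $\eta$ kills all the terms which lie in $V$, and leaves
$$\sum_{i=0}^nc_i\,(u_j^N)^i=0.$$

\smallskip
\emph{Step 3: comparison of degrees.} Let $i_1$ be the largest index with $c_{i_1}\neq0$. Then
$$c_{i_1}=-\sum_{i<i_1}c_i\,(u_j^N)^{i-i_1}.$$
Thus $c_{i_1}$ vanishes at each pole of $u_j^N$, to order at least that of the pole. Writing $\deg u_j$ for the degree of the polar divisor of $u_j$, we get
$$N\deg u_j\leq\deg E+m\deg D'\leq\deg E+n(n+1)^{12}h.$$
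The sections $\sigma_j(x)$ have no common zero, so $D_0$ is the supremum of the polar divisors of the $u_j$. Hence $h\leq\sum_{j\in J\setminus\{0\}}\deg u_j$. This sum has at most $n$ terms, and $\deg E\geq0$. Therefore
$$Nh\leq n\deg E+n^2(n+1)^{12}h,$$
which is (b).
\end{proof}

\begin{thm}\label{thmjets}
Let $n\geq2$, $\ell=(n+1)^4$ and $d\geq(n+1)^{15}$. Then the open set $U_d\subseteq\HH^0(\MM,L^d)$ is not empty. In particular, $\JJ(\XX_F)$ is affine for a general section $F$.
\end{thm}
\begin{proof}
Take $F$ as above and put $\theta=1-ne\ell/N'$, which is positive by \eqref{eqnum}. By Lemma \ref{lemestimate}, on the normalization $C$ of any integral curve in $\Pi_F$ we have
$$\deg_CW=\deg E-e\ell h\geq\theta\deg E.$$
So the class $c_1(W)-\theta\,c_1(\det E_e)$ is nef on $\Pi_F$. Since $\det E_e$ is ample, $c_1(W)$ is the sum of a nef class and an ample rational class. Hence $W$ is ample on $\Pi_F$ \cite{Kle66}. We conclude by Proposition \ref{propopen}.
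\end{proof}

\section{Rational points on general hypersurfaces}

We return to the global function field $k$. A \emph{polynomial over $k_0$} on a finite-dimensional $k$-vector space will mean a polynomial, with coefficients in $k_0$, in the coordinates with respect to a $k_0$-basis.

\begin{thm}\label{thmmain}
Let $M$ be a smooth projective $k$-scheme of pure dimension $n\geq2$, with a very ample line bundle $L$. Let $d\geq(n+1)^{15}$, and let $q\geq(n+1)^4$ be a power of $p$. There is a nonzero polynomial $\Delta$ over $k_0=k^q$ on $\HH^0(M,L^d)$ such that, whenever $\Delta(F)\neq0$, the zero scheme $X\subset M$ of $F$ is smooth and $\RR_qX$ is affine.

Consequently, let $K/k$ be a finite separable extension, $S$ a finite set of places of $K$, and $Y$ a scheme finite over $X_K$ (for example $Y=X_K$). Then $Y(K)$ is finite and
$$Y(K)=Y(\A_K^S)^{\Br,q}.$$
If $Y(K)=\varnothing$, then finitely many cyclic algebras of degree $p$ on $\RR_qY$ suffice to show that the right side is empty. In particular, the Brauer-Manin obstruction on $\RR_qY$ is the only obstruction to the Hasse principle and to weak approximation on $Y$.
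\end{thm}
\begin{proof}
Let $\kappa$ be an algebraic closure of $k$, hence of $k_0$, and let $t\in k\setminus k^p$. Then
$$\Lambda'\coloneqq k\otimes_{k_0}\kappa=\kappa[\varepsilon]/(\varepsilon^q),\qquad\varepsilon=t\otimes1-1\otimes t.$$
Put $\ell=(n+1)^4\leq q$ and $\Lambda=\Lambda'/(\varepsilon^\ell)$. We regard both rings as $k$-algebras through the first tensor factor, and we apply Theorem \ref{thmjets} to $\MM=M\otimes_k\Lambda$.

Write $\Gamma=\HH^0(M,L^d)$. The $\kappa$-linear map
\begin{equation}\label{eqsurj}
\Gamma\otimes_{k_0}\kappa=\Gamma\otimes_k\Lambda'\longrightarrow\Gamma\otimes_k\Lambda=\HH^0(\MM,L^d)
\end{equation}
is surjective. So the preimage of $U_d$ is a nonempty open set. It contains the nonvanishing locus of some nonzero polynomial with coefficients in $\kappa$. Expand this polynomial in a basis of $\kappa$ over $k_0$, and let $\Delta_1$ be a nonzero component. It is a polynomial over $k_0$, and every $F\in\Gamma$ with $\Delta_1(F)\neq0$ maps into $U_d$.

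For such an $F$, with zero scheme $X$, the jet space $\JJ(X\otimes_k\Lambda)$ is affine. Now $(\RR_qX)_\kappa$ is the Weil restriction of $X\otimes_k\Lambda'$ from $\Lambda'$ to $\kappa$. Reduction modulo $\varepsilon^\ell$ gives a morphism
$$(\RR_qX)_\kappa\longrightarrow\JJ(X\otimes_k\Lambda).$$
This morphism is affine. Indeed, as $V$ runs over the affine open subschemes of $X$, the affine schemes $\JJ(V\otimes_k\Lambda)$ cover the target, and their preimages are the affine schemes $(\RR_qV)_\kappa$. Hence $(\RR_qX)_\kappa$ is affine, and so is $\RR_qX$.

By Bertini's theorem, $X$ is smooth when $F$ avoids the zeros of some nonzero polynomial on the $k$-vector space $\Gamma$. Its $q$-th power is a polynomial $\Delta_2$ over $k_0$. We take $\Delta=\Delta_1\Delta_2$. The remaining assertions follow from Lemma \ref{lemstab} and from Proposition \ref{proparith}, applied over $K$.
\end{proof}

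For every place $v$, the condition $\Delta\neq0$ defines a dense open subset of $\HH^0(M,L^d)\otimes_kk_v$. It also holds with probability one when equations are ordered by height, in the following sense. Let $B$ be the smooth projective curve with function field $k$.

\begin{prop}\label{propdens}
Fix a $k$-basis of $\HH^0(M,L^d)$ and a nonzero effective divisor $D$ on $B$. Among the sections $F$ whose coordinates lie in $\HH^0(B,\OO(jD))$, the proportion with $\Delta(F)=0$ tends to $0$ as $j\to\infty$.
\end{prop}
\begin{proof}
Let $t\in k\setminus k^p$, and let $D^*$ be an effective divisor which bounds the poles of $1,t,\ldots,t^{q-1}$. The divisors $D^{(j)}=\lfloor(jD-D^*)/q\rfloor$ have degree tending to infinity. Let $T_j\subset k_0$ be the finite additive group of $q$-th powers of elements of $\HH^0(B,\OO(D^{(j)}))$. Then $\HH^0(B,\OO(jD))$ contains $\bigoplus_{i<q}t^i\,T_j$, so it is a disjoint union of cosets of this group.

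Multiplying the given $k$-basis by the $t^i$ gives a $k_0$-basis. In the corresponding coordinates, our set of sections is a disjoint union of translates of a Cartesian power of $T_j$. On each translate, the proportion of zeros of $\Delta$ is at most $\deg\Delta/\#T_j$, by the Schwartz-Zippel bound. This tends to $0$.
\end{proof}

\section{Counterexamples}

We end with two complements to Theorem \ref{thmmain}:
\begin{itemize}
\item the Weil restriction cannot be omitted, even for the Hasse principle;
\item some condition on the equation, beyond smoothness, is necessary in every degree.
\end{itemize}
Both use the equality $\Br(X)=\Br(k)$ for smooth hypersurfaces of dimension at least $3$, recalled in the introduction.

\begin{prop}\label{prophasse}
Let $n\geq4$ and $d\geq(n+2)^{15}$, and let $q\geq(n+2)^4$ be a power of $p$. There is a smooth hypersurface $Y\subset\PP^n_k$ of degree $d$ such that
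$$Y(\A)^{\Br}=Y(\A)\neq\varnothing\qquad\text{and}\qquad Y(\A)^{\Br,q}=Y(k)=\varnothing.$$
\end{prop}
\begin{proof}
We first find a smooth hypersurface $X\subset\PP^{n+1}_k$ of degree $d$ which has a rational point and for which $\RR_qX$ is affine. Use the notation of the proof of Theorem \ref{thmmain}, with $M=\PP^{n+1}_k$. The group $\mathrm{GL}_{n+2}(\Lambda)$ acts on $\MM$, preserving $\Pi$ and $W$, so it preserves $U_d$. A general member of $U_d$ defines a smooth $\Lambda$-scheme, which has a $\Lambda$-point. The group can move this point to $(1:0:\cdots:0)$. Hence $U_d$ meets $\Gamma'\otimes_k\Lambda$, where $\Gamma'\subset\Gamma$ is the space of forms vanishing at $(1:0:\cdots:0)$. A general member of $\Gamma'$ is smooth. We obtain $X$ by repeating the proof of Theorem \ref{thmmain} with $\Gamma'$ in place of $\Gamma$ in \eqref{eqsurj}.

By Proposition \ref{proparith}(b), $X(k)$ is finite. We will take for $Y$ a hyperplane section of $X$ which avoids it. There is a finite set $S$ of places such that, for $v\notin S$, every hyperplane section of $X$ has a $k_v$-point. To see this, let $v$ be a place where $X$ has smooth reduction. A hyperplane section of a smooth hypersurface of degree at least $2$ has only finitely many singular points. Since the section has dimension $n-1\geq3$, it is geometrically integral. By the Lang-Weil estimates, it has a smooth $\mathbf F_v$-point once $\#\mathbf F_v$ is large in terms of $n$ and $d$. This point lifts by Hensel's lemma.

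For $v\in S$, the hyperplanes which meet $X$ transversally at some $k_v$-point form a $v$-adically open set. It is not empty, since $X(k_v)\neq\varnothing$. The hyperplanes which avoid $X(k)$ and have smooth intersection with $X$ form a nonempty Zariski open set. By weak approximation on the dual projective space, some $k$-hyperplane satisfies all these conditions. Let $Y$ be its intersection with $X$.

Then $Y(\A)\neq\varnothing$ and $Y(k)=\varnothing$. As $\Br(Y)=\Br(k)$, we have $Y(\A)^{\Br}=Y(\A)$. On the other hand, $\RR_qY$ is affine by Lemma \ref{lemstab}. So $Y(\A)^{\Br,q}=Y(k)$ by Proposition \ref{proparith}(a).
\end{proof}

\begin{exmp}
Let $\mathbf F$ be the constant field of $k$. Let $X_0\subset\PP^n_{\mathbf F}$ be a smooth hypersurface with $n\geq4$ and $X_0(\mathbf F)\neq\varnothing$, and put $X=X_0\otimes_{\mathbf F}k$. Since $\mathbf F\subset k_0$, there is an adjunction morphism
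$$X_0\otimes_{\mathbf F}k_0\longrightarrow\RR_qX.$$
The Brauer group of its source is $\Br(k_0)$. Hence every point of $X_0(\A_0)$ lies in $X(\A)^{\Br,q}$. Each residue field $\mathbf F_v$ embeds in $k_{0,v}$, so
$$\prod\nolimits_vX_0(\mathbf F_v)\subseteq X(\A)^{\Br,q}\qquad\text{for every }q.$$
The product on the left is uncountable, whereas $X(k)$ is countable. So the equality of Theorem \ref{thmmain} fails for $X$, whatever its degree. Thus the condition $\Delta(F)\neq0$ is in part a requirement that the equation vary along the curve $B$.
\end{exmp}

\end{document}
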